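\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\mn}[1]{\mathsf{#1}}
\newcommand{\dl}[1]{\ensuremath{\mathcal{#1}}}
\newcommand{\EL}{\ensuremath{\mathcal{EL}_\bot}}
\newcommand{\ELIF}{\ensuremath{\mathcal{ELIF}_\bot}}
\newcommand{\dec}[3]{\ensuremath{\mathrm{#1QA}^{\mathit{#2}}_{#3}}}
\newcommand{\Ack}{\textsc{Ackermann}}
\newcommand{\NExp}{\textsc{NExpTime}}
\newcommand{\ExpNP}{\ensuremath{\mathrm{EXP}^{\mathrm{NP}}}}
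\newcommand{\Ind}{\mn{Ind}}
\newcommand{\tp}{\mn{tp}}
\newcommand{\rl}{\mn{rl}}
\newcommand{\rep}{\mn{rep}}
\newcommand{\func}{\mn{func}}
\newcommand{\cost}{\mathit{cost}}
\newcommand{\optc}{\mathit{optc}}
\newcommand{\dif}{\mathrel{\#}}

\title{Cost-Based Semantics for Weighted Knowledge Bases\\ with Inverse Roles and Counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cost-based semantics evaluate queries over an inconsistent weighted knowledge base using only the interpretations of bounded or optimal cost. Their combined complexity has been studied up to the description logic \dl{ALCO}, and their data complexity up to \dl{ALCHIO}. We determine both for all description logics between \ELIF{} and \dl{ALCHOIQ}. Certain answers to conjunctive queries are \Ack-complete in combined complexity. In data complexity, they are coNP-complete for a fixed cost bound, whereas under optimal cost they are primitive recursive for each ontology and query but admit no uniform primitive recursive bound. All other problems keep the data complexity they have in \EL. Our proofs also show that classical conjunctive query entailment is \Ack-complete for \dl{ALCOIF} and \dl{ALCHOIQ}, and undecidable for \dl{SHOIF}.
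\end{abstract}

\section{Introduction}

In ontology-mediated query answering, a dataset (ABox) is queried together with an ontology (TBox), often written in a description logic (DL). Classical entailment stops being useful once the two contradict each other. The cost-based semantics of Bienvenu, Bourgaux and Jean \cite{BBJ} address this by weighting axioms and assertions, charging each interpretation for its violations, and retaining the interpretations of bounded or optimal cost. Their main result classifies the resulting decision problems for DLs between \EL{} and \dl{ALCO}. Bienvenu and Mani\`ere \cite{BM} extended the data complexity analysis to \dl{ALCHIO} and supplied the missing $\Delta^p_2$ upper bound for the optimal-cost certain semantics.

Neither work covers functionality or number restrictions, which are listed as open in \cite{BBJ}. One obstacle is that finite interpretations no longer suffice. Another is that soft axioms can imitate nominals, so one meets the classical problem of conjunctive query (CQ) entailment with nominals, inverse roles and counting. Rudolph and Glimm \cite{RG} proved that problem decidable, but without any complexity bound. To our knowledge, the best lower bound so far is co-\textsc{N2ExpTime} \cite{GKL}, and decidability has remained open when the query may use transitive roles.

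In this paper, we carry the classification to \dl{ALCHOIQ}, with soft role inclusions and soft number restrictions. Table~\ref{tab} gives the results. For most problems, the data complexity stays the same as in \EL. The exception concerns certain answers to CQs. As soon as inverse roles and functionality are both present, they are \Ack-complete in combined complexity, and under optimal cost every primitive recursive language reduces to them for some fixed TBox and query. If either inverse roles or counting is dropped, the $\Delta^p_2$ bound holds. If one transitive role and one role inclusion are added, the problem becomes undecidable. We obtain as a by-product the exact combined and data complexity of classical CQ entailment in \dl{ALCHOIQ}, and its undecidability in \dl{SHOIF}, hence in the DLs underlying OWL~DL and OWL~2~DL. One of our lower bounds also corrects a claim of \cite{BBJ} about cost bounds written in binary (Remark~\ref{rem:corr}).

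Sections 2 and 3 fix the setting. Section 4 treats combined complexity and Section 5 data complexity. Related work and open questions are the subject of Sections 6 and 7. Two longer proofs are given in the appendix.

\begin{table}[t]
\centering\small
\begin{tabular}{lccccc}
\toprule
& BCS, \dec{I}{b}{p}, & & & \dec{I}{opt}{p}, \dec{C}{opt}{p}, & \\
& \dec{C}{b}{p} & \dec{I}{b}{c} & \dec{C}{b}{c} & \dec{I}{opt}{c} & \dec{C}{opt}{c}\\
\midrule
Combined & \NExp & co\NExp & \Ack$^\ddag$ & \ExpNP$^{\,\ddag}$ & \Ack$^\ddag$\\
\midrule
Data & NP & coNP & coNP & $\Delta^p_2$ / $\Theta^p_2{}^{\,\dag}$ & PR$^\ddag$\\
\bottomrule
\end{tabular}
\caption{Completeness results for all DLs between \EL{} and \dl{ALCHOIQ}, with numbers in binary. $^\ddag$: the lower bound is for DLs containing \ELIF, and uses only the weights $1$ and $\infty$. $^\dag$: for unary or bounded assertion weights. PR means that the problem is primitive recursive for each TBox and query, and that every primitive recursive language reduces to it for some TBox and query. This entry drops to $\Delta^p_2$ / $\Theta^p_2$ for \dl{ALCHIO} and \dl{ALCHOQ}. The other data lower bounds are from \cite{BBJ}.}
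\label{tab}
\end{table}

\section{Preliminaries}

\subsubsection*{Syntax}
A \emph{role} is a role name $r$ or its inverse $r^-$. The concepts of \dl{ALCHOIQ} are given by
\[ C ::= \top \mid A \mid \{a\} \mid \neg C \mid C\sqcap C \mid {\geq} n\, r.C, \]
where $A$ is a concept name, $a$ an individual, $r$ a role, and $n\geq1$ is written in binary. We treat $\bot$, $\sqcup$, $\exists r.C$, $\forall r.C$ and ${\leq} n\,r.C$ as abbreviations. A \emph{TBox} $\T$ is a finite set of concept inclusions $C\sqsubseteq D$ and role inclusions $r\sqsubseteq s$. We write $\func(r)$ for ${\geq}2\,r.\top\sqsubseteq\bot$. An \emph{ABox} $\A$ is a finite set of assertions $A(a)$ and $r(a,b)$, and a \emph{knowledge base} (KB) is a pair $\K=\langle\T,\A\rangle$.

The DL \dl{ALCHOQ} has no inverse roles, and \dl{ALCHIO} allows only $n=1$. In \dl{ALCOIF} there are no role inclusions, and $n>1$ occurs only in axioms $\func(r)$. The DL \EL{} has only concept inclusions built from $\top$, $\bot$, concept names, $\sqcap$ and $\exists r.C$ with $r$ a role name. Adding inverse roles and axioms $\func(r)$ to it gives \ELIF. Finally, \dl{SHOIF} adds role inclusions and transitivity axioms to \dl{ALCOIF}, where functional roles have no transitive subrole.

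\subsubsection*{Semantics}
Interpretations $\I=(\Delta^\I,\cdot^\I)$ are defined as usual and may be infinite. The individuals of the input belong to the domain and denote themselves.\footnote{In \cite{BBJ}, an individual may be left out of the domain at the price of violating its assertions. This makes no difference: our algorithms can guess which individuals are present, and in our reductions every individual occurs in an assertion of infinite weight.}

\subsubsection*{Queries}
A \emph{Boolean conjunctive query} (BCQ) is an existentially closed, non-empty conjunction of atoms $A(t)$ and $r(t,t')$, whose terms are variables or individuals. An \emph{instance query} (IQ) has one atom. A \emph{match} is an assignment that makes all atoms true. An interpretation \emph{avoids} a set of BCQs if it satisfies none of them.

\section{Weighted Knowledge Bases}

We use the framework of \cite{BBJ}, with violations of role inclusions counted as in \cite{BM}.

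\begin{definition}
A \emph{weighted knowledge base} (WKB) $\K_\omega$ is a KB together with a function $\omega:\T\cup\A\to\mathbb N_{>0}\cup\{\infty\}$. Statements of weight $\infty$ are \emph{hard} and the others are \emph{soft}. The \emph{violations} of $C\sqsubseteq D$ in $\I$ are the elements of $C^\I\setminus D^\I$, and those of $r\sqsubseteq s$ are the pairs in $r^\I\setminus s^\I$. A false assertion has one violation. The value $\cost(\I)$ is the total weight of all violations, and $\optc(\K_\omega)$ is the least cost of an interpretation.
\end{definition}

\begin{definition}
We write $\K_\omega\models^k_c q$ (\emph{certain}) if every interpretation of cost at most $k$ satisfies the BCQ $q$, and $\K_\omega\models^k_p q$ (\emph{possible}) if some such interpretation does. The \emph{opt-cost} semantics take $k=\optc(\K_\omega)$.
\end{definition}

\begin{example}
Let $A(a)$, $B(a)$, $A\sqsubseteq\exists r.A$ and $\func(r^-)$ be hard, and give $B\sqcap\exists r^-.\top\sqsubseteq\bot$ weight~$1$. An infinite $r$-path from $a$ has cost $0$. In a finite interpretation of the hard statements, however, $a$ must have an $r$-predecessor. So no finite interpretation is optimal, and the small-interpretation arguments of \cite{BBJ,BM} do not apply.
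\end{example}

\subsubsection*{Decision Problems}
Given $\K_\omega$ and an integer $k$, \emph{bounded cost satisfiability} (BCS) asks whether $\optc(\K_\omega)\leq k$. Given also $q$, the problems \dec{C}{b}{c} and \dec{C}{b}{p} ask whether $\K_\omega\models^k_c q$ and $\K_\omega\models^k_p q$. Their opt-cost versions are \dec{C}{opt}{c} and \dec{C}{opt}{p}, and we write IQA for the restrictions to IQs. If $\optc(\K_\omega)=\infty$, then every BCQ is opt-cost possible and none is opt-cost certain.

\subsubsection*{Complexity Measures}
Combined complexity counts the whole input. Data complexity fixes the weighted TBox, the query and $k$. Weights and $k$ are in binary unless stated otherwise, and $|\cdot|$ denotes encoding length. The classes $\Delta^p_2$ and \ExpNP{} are polynomial and exponential time with an NP oracle, and $\Theta^p_2$ restricts $\Delta^p_2$ to logarithmically many calls.

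Let $F_0(x)=x+1$ and $F_{j+1}(x)=F_j^{x+1}(x)$, where the exponent denotes iteration. The value $F_j(x)$ is monotone in $j$ and $x$. Each $F_j$ is primitive recursive, and each primitive recursive function is eventually below some $F_j$. The class \Ack{} consists of the problems decidable in time $F_{f(n)}(f(n))$ for a primitive recursive $f$. It is unaffected by complement, nondeterminism and elementary overhead, and hardness refers to primitive recursive reductions \cite{Schmitz}.

\section{Combined Complexity}

This section proves the first line of Table~\ref{tab} and then considers transitive roles.

\subsection{Upper Bounds}\label{sec:ub}

Fix an \dl{ALCHOIQ} WKB $\K_\omega$ and a BCQ $q$ (for BCS, omit $q$). Let $\Ind$ be the set of their individuals and $\kappa=|\T|+|q|$. Assertions whose predicate occurs in neither $\T$ nor $q$ can be made true at no cost, so we ignore them. Let $\mn{cl}$ consist of the subconcepts of $\T$ and the concept names of $q$. Let $m\geq 1$ bound the sum of the numbers $n$ over all ${\geq}n\,r.C\in\mn{cl}$; we can take $m=2^{O(\kappa)}$.

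A \emph{label} is a set of roles over the role names of $\T$ and $q$, and $\rl(d,e)$ is the label of all roles containing $(d,e)$. A \emph{type} is a subset of $\mn{cl}$ that respects $\top$, $\neg$ and $\sqcap$, together with a \emph{loop label} closed under inverses. The type $\tp(d)$ of an element records the concepts it satisfies and $\rl(d,d)$.

\begin{definition}
A \emph{slot} is a pair $(\rho,t')$ of a label and a type. It \emph{contributes} to ${\geq}n\,r.C$ if $r\in\rho$ and $C\in t'$. It is \emph{counted} by a type $t$ if it contributes to some ${\geq}n\,r.C\in\mn{cl}$ that is not in $t$. A \emph{star} is a type $t$, with loop label $\rho_t$, and a finite list of slots, such that each ${\geq}n\,r.C\in\mn{cl}$ is in $t$ iff at least $n$ members of the list extended by $(\rho_t,t)$ contribute to it.
\end{definition}

\begin{lemma}\label{lem:truth}
Assign a star to each element $u$ of an interpretation $\J$, and let $t_u$ be its type. Suppose that for every $u$:
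\begin{enumerate}
\item[(i)] the concept names, nominals and loops at $u$ are those of $t_u$;
\item[(ii)] the slots of $u$ are filled by pairwise distinct elements $v\neq u$, where $v$ \emph{fills} the slot $(\rl(u,v),t_v)$;
\item[(iii)] for every other $v\neq u$, the slot $(\rl(u,v),t_v)$ is not counted by $t_u$.
\end{enumerate}
Then $\tp(u)=t_u$ for all $u$.
\end{lemma}
\begin{proof}
We use induction on concepts, where only ${\geq}n\,r.C$ needs an argument. If it is in $t_u$, then the fillers and the loop provide $n$ $r$-successors in $C$. If not, then by (iii) every $r$-successor in $C$ is a filler or $u$ itself, so there are fewer than $n$.
\end{proof}

Conversely, any interpretation $\I$ yields stars. For each element $d$ and each ${\geq}n\,r.C\in\mn{cl}$, select $n$ of the $r$-successors of $d$ in $C$, or all of them if there are fewer. The selected elements other than $d$ are the \emph{witnesses} of $d$. There are at most $m$, and we list them without repetition as $d\cdot1,d\cdot 2,\dots$ The slots $(\rl(d,d\cdot i),\tp(d\cdot i))$ form a star with type $\tp(d)$, and
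\begin{equation}\label{eq:unc}
\text{if $e\neq d$ is not a witness of $d$, then $(\rl(d,e),\tp(e))$ is not counted by $\tp(d)$.}
\end{equation}
Two elements are \emph{mutual} if each is a witness of the other.

As long as no CQ has to be avoided, it is enough to know how often each star occurs.

\begin{proposition}\label{prop:count}
\begin{enumerate}
\item[(1)] BCS is decidable in nondeterministic time polynomial in $|\K_\omega|+|k|+2^\kappa$. This remains true if the interpretation must have no $r$-loop, for a given role name $r$.
\item[(2)] For every $\I$ of finite cost, some $\J$ of finite cost satisfies the same assertions of $\A$ and has at most $(|\Ind|+2)^{2^{O(\kappa)}}$ violations of TBox axioms.
\end{enumerate}
\end{proposition}

The proof, in Appendix~\ref{app:count}, adapts the integer programming method of Pratt-Hartmann \cite{PH}.

\begin{theorem}\label{thm:nexp}
For \dl{ALCHOIQ}, BCS and \dec{C}{b}{p} are in \NExp, \dec{I}{b}{c} is in co\NExp, and \dec{C}{opt}{p} and \dec{I}{opt}{c} are in \ExpNP.
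\end{theorem}
\begin{proof}
Proposition~\ref{prop:count}(1) gives the bound for BCS. For \dec{C}{b}{p}, proceed as in \cite{BBJ}: guess a substitution of old or fresh individuals for the variables of $q$, add the resulting atoms as hard assertions, and test BCS. The negation of an IQ is either $\neg\exists x\,r(x,x)$ or a hard concept inclusion, such as $\{a\}\sqcap\exists r.\{b\}\sqsubseteq\bot$. So the complement of \dec{I}{b}{c} also falls under Proposition~\ref{prop:count}(1).

By Proposition~\ref{prop:count}(2), a finite optimal cost satisfies
\begin{equation}\label{eq:optc}
\optc(\K_\omega)\leq W\cdot\bigl(|\A|+(|\Ind|+2)^{2^{O(\kappa)}}\bigr),
\end{equation}
where $W$ is the largest finite weight. Binary search therefore finds $\optc(\K_\omega)$ with exponentially many BCS tests, each of which is an NP question of exponential length. One more such question decides the query.
\end{proof}

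To avoid a CQ, we would like to unravel a countermodel $\I$ into a forest whose nodes may link back to a finite set $S$ of roots. But if an element is mutual with a root, then copying it may violate a number restriction at that root. Adding such elements to $S$ creates new ones, possibly forever. We show that one can stop at a finite $S$, by replacing each remaining element with a harmless look-alike.

Put $h=|q|+2$ and extend the notation $d\cdot i$ to words $w$ over $\{1,\dots,m\}$. An \emph{address} of $d$ is a word $w$ with $|w|\leq h$ such that $d\cdot w$ is defined. The \emph{shape} of $d$ consists of its addresses, the types $\tp(d\cdot w)$ for addresses $w$, and the labels $\rl(d\cdot w,d\cdot wi)$ for addresses $wi$. There are at most $L=(m+1)^h$ addresses, and the number $Z$ of possible shapes is elementary in $\kappa$. Neither depends on the ABox.

Given $S\subseteq\Delta^\I$ and $n\leq h$, write $d\preceq_n e$ if the shapes of $d$ and $e$ agree on words of length at most $n$, and for all such addresses $w$,
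\[ e\cdot w\in S \quad\text{implies}\quad d\cdot w=e\cdot w. \]
This relation is reflexive and transitive. For $n\geq1$, $d\preceq_n e$ implies $d\cdot i\preceq_{n-1}e\cdot i$.

\begin{lemma}\label{lem:generic}
For every finite $S_0\subseteq\Delta^\I$, there are a finite $S\supseteq S_0$ and a map $d\mapsto d^*$ from $\Delta^\I\setminus S$ to itself, with image $G$, such that:
\begin{enumerate}
\item[(G1)] $d\preceq_h d^*$ for all $d\notin S$;
\item[(G2)] no element of $G$ is mutual with an element of $S$;
\item[(G3)] $|S|+|G|\leq F_{2L+2}(|S_0|+Z+L)$.
\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{pattern} is a shape together with a partial map $\pi$ from its addresses to $S$ that is \emph{closed}: if $\pi(w)=b$ and $wi$ is an address, then $\pi(wi)=b\cdot i$. Its \emph{rank} is the number of addresses on which $\pi$ is undefined. An \emph{instance} of the pattern is an element $d$ of that shape with $d\cdot w=\pi(w)$ wherever $\pi$ is defined. The instance is \emph{generic} if $d\cdot w\notin S$ at all other addresses.

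We maintain $S$ and a set $\Pi$ of patterns such that every pattern has an instance and every element is an instance of some pattern. Initially $S=S_0$, and $\Pi$ contains each realized shape with the empty map. While some $P\in\Pi$, with map $\pi$, has no generic instance, perform the following step. Remove $P$. Consider each pair $(w,b)$ such that $\pi(w)$ is undefined, $b\in S$, and $d\cdot w=b$ for some instance $d$ of $P$. For each of them, add the pattern that extends $\pi$ by $wv\mapsto b\cdot v$ for all addresses $wv$. Then add all these values $b\cdot v$ to $S$.

Each new pattern is well defined, since it agrees with the instance $d$. It is closed and has smaller rank than $P$. As no instance of $P$ was generic, each is an instance of a new pattern, so the invariant is preserved.

Call $N=|S|+|\Pi|+L$ the \emph{size}. A step multiplies $|S|$ by at most $L$ and adds at most $L|S|$ patterns, so the new size is at most $2N^2\leq F_2(N)$. We claim that a sequence of consecutive steps that starts at size at most $N$, and removes only patterns of rank at most $j$, is finite and keeps the size at most $F_{2j+2}(N)$. For $j=0$ there is no step, because every instance of a pattern of rank $0$ is generic. For $j>0$, no pattern of rank $j$ is created, so at most $N$ steps remove one. These steps cut the sequence into at most $N+1$ pieces covered by the induction hypothesis. The size is thus bounded by
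\[ F_{2j}^{2N+1}(N)\leq F_{2j+1}(F_{2j+1}(N))\leq F_{2j+2}(N). \]

The claim for $j=L$ shows that the process terminates. Fix one generic instance of each final pattern. For $d\notin S$, choose a pattern of which $d$ is an instance, with map $\pi$, and let $d^*$ be its fixed generic instance. This gives (G3). If $d^*\cdot w\in S$, then $\pi(w)$ is defined, so $d\cdot w=d^*\cdot w$. This proves (G1) and, for the empty word, $d^*\notin S$. Finally, suppose that $d^*\cdot i=b\in S$ and $b\cdot j=d^*$. Then $\pi(i)=b$, and closure gives $d^*=\pi(ij)\in S$, a contradiction. So (G2) holds.
\end{proof}

The forests we build have the following finite descriptions.

\begin{definition}
A \emph{blueprint} consists of a finite interpretation, whose elements are called \emph{roots} and include $\Ind$, and a finite set of \emph{states}. Each root and state has a star with at most $m$ slots. Each slot carries one instruction: use a given root, use the parent (for states only), or create a child in a given state.

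The \emph{unfolding} starts from the roots and executes the instructions. The child created for slot $i$ of $u$ is called $ui$. It receives the concept names and loops of its type, and each new edge receives the label of the slot that creates it. The blueprint is \emph{valid} if its unfolding satisfies (i)--(iii) of Lemma~\ref{lem:truth}, with the instructed fillers, and no TBox violation involves a non-root.
\end{definition}

The \emph{pieces} of a match in an unfolding are the connected components, under parent--child edges, of the non-roots in its image. Each piece has a top node $u$ and consists of nodes $uw$ with $|w|<|q|$. There are no edges between different pieces.

\begin{lemma}\label{lem:check}
One can decide whether a blueprint is valid and has an unfolding of cost at most $k$ that avoids $q$. The time is elementary in the size of the input and the blueprint, and polynomial when $\T$ and $q$ are fixed.
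\end{lemma}
\begin{proof}
Validity concerns only a node and its neighbours, so it can be read off the roots, the reachable states and their instructions. By Lemma~\ref{lem:truth}, the cost of a valid unfolding $\J$ is determined by the roots and their types.

Let $\J_0$ contain the roots and the first $|q|$ levels below them. For each reachable state, add a separate copy of a node in that state and of the first $|q|$ levels below it, linked to the roots as instructed. Then $\J_0$ maps homomorphically to $\J$, fixing the roots. Conversely, any match in $\J$ can be moved to $\J_0$. A piece whose top node is a child of a root is already there, and any other piece goes to the copy for the state of its top node. So it suffices to evaluate $q$ on $\J_0$, which has at most $(m+1)^{|q|+1}$ elements per root and state.
\end{proof}

\begin{proposition}\label{prop:forest}
Let $\I$ have finite cost and avoid $q$. Let $S_0$ consist of the individuals of $\T$ and all elements occurring in TBox violations, and let $S$ and $G$ be as in Lemma~\ref{lem:generic}. There is a valid blueprint with roots $S\cup\Ind$ and at most $(m+1)|G|$ states whose unfolding $\J$ avoids $q$ and has the same cost as $\I$.
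\end{proposition}
\begin{proof}
Interpret the roots $D=S\cup\Ind$ as in $\I$. The states are the pairs $(x,j)$ with $x\in G$ and $0\leq j\leq m$. A root $x$ and a state $(x,j)$ both receive the star of $x$ in $\I$, and we write $\rep(u)=x$ for a corresponding node $u$. The instruction for slot $i$, with $y=x\cdot i$, is as follows.
\begin{enumerate}
\item[(a)] For a root with $y\in D$, use the root $y$.
\item[(b)] For a state $(x,j)$ with $i=j$, use the parent.
\item[(c)] For a state $(x,j)$ with $i\neq j$ and $y\in S$, use the root $y$.
\item[(d)] Otherwise $y\notin S$. Create a child in state $(y^*,j')$, where $y\cdot j'=x$ if $x$ is a witness of $y$, and $j'=0$ if not.
\end{enumerate}

\emph{Validity and cost.} Condition (i) holds because the individuals of $\T$ are in $S$. Edges between roots are as in $\I$, so they are covered by (a) and \eqref{eq:unc}.

Consider an edge made by (d). Since $y$ and $y^*$ have the same shape, the child fills slot $i$. If $j'>0$, then slot $j'$ of $y^*$ is $(\rl(y,x),\tp(x))$, which the parent fills. If $j'=0$, then by \eqref{eq:unc} the edge is not counted at the child.

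An edge made by (c) fills slot $i$. By (G2), $x$ is not a witness of $y$, so by \eqref{eq:unc} the edge is not counted at the root $y$.

Two instructions could create edges on the same pair only if the child $ai$ of a root $a\in S$ used (c) to link to $a$. But $(a\cdot i)^*\cdot i'=a$ implies $(a\cdot i)\cdot i'=a$ by (G1), so such a slot $i'$ falls under (b). Hence (ii) and (iii) hold, and every node $u$ has type $\tp(\rep(u))$.

Every non-root has the type of an element outside $S$. Every new edge has the label of a pair of $\I$ with an endpoint outside $S$. So neither causes a violation, and $\I$ and $\J$ have exactly the same violations.

\emph{The query.} Suppose that $q$ has a match in $\J$. For a piece with top node $u$, put $y_u=a\cdot i$ if $u$ is the child $ai$ of a root $a$, and $y_u=\rep(u)$ otherwise. For all nodes $uw$ of the piece,
\[ y_u\cdot w\preceq_{h-|w|}\rep(uw). \]
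For the empty word, this is (G1) or reflexivity. The induction step follows from
\[ y_u\cdot wi\preceq_{h-|w|-1}\rep(uw)\cdot i\preceq_h\rep(uwi). \]
Map each node $uw$ of the piece to $y_u\cdot w$, and each root to itself. Agreement of shapes shows that this preserves concept names, loops and the edges inside a piece. The choice of $y_u$ preserves the edge from a root to its child. An edge made by (c) is preserved because $\rep(uw)\cdot i\in S$ implies $y_u\cdot wi=\rep(uw)\cdot i$, with the same label. We obtain a match of $q$ in $\I$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:ackub}
\dec{C}{b}{c} and \dec{C}{opt}{c} for \dl{ALCHOIQ} are in \Ack.
\end{theorem}
\begin{proof}
If $\cost(\I)\leq k$, then $|S_0|\leq 2k+|\T|$. By Proposition~\ref{prop:forest}, $\K_\omega\not\models^k_c q$ iff there is a valid blueprint, of cost at most $k$ and avoiding $q$, with
\begin{equation}\label{eq:size}
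|S|+|G|\leq F_{2L+2}(2k+|\T|+Z+L).
\end{equation}
The numbers $L$, $Z$ and $k$ are elementary in the input size. We guess the blueprint and apply Lemma~\ref{lem:check}. For \dec{C}{opt}{c}, we first compute $k=\optc(\K_\omega)$ as in Theorem~\ref{thm:nexp}.
\end{proof}

\subsection{Lower Bounds}

Our first reduction obtains a grid from a cardinality bound, an idea due to Tobies \cite{Tobies}.

\begin{theorem}\label{thm:grid}
For \EL, BCS and \dec{I}{b}{p} are \NExp-hard, and \dec{I}{b}{c} is co\NExp-hard.
\end{theorem}
\begin{proof}
We reduce from tiling a $2^n\times2^n$ square. An instance gives horizontal and vertical compatibility relations, a set of allowed tiles for each of the first $n$ positions of the bottom row, and one such set for the rest of that row. This problem is \NExp-hard by the usual encoding of computation tableaux.

The concept $\mn G$ holds the cells, $X_i$ and $Y_i$ ($i<n$) are coordinate bits, and $T_\theta$ stands for tile $\theta$. The hard assertions are $\mn V(v_j)$ and $\mn V_j(v_j)$ for $j\in\{0,1\}$, together with $\mn G(o)$ and all $\bar X_i(o)$, $\bar Y_i(o)$. For each $A$ among the $X_i$, $Y_i$, $T_\theta$, we take the hard axioms
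\[ \mn G\sqsubseteq\exists r_A.\mn V,\qquad \exists r_A.\mn V_1\sqsubseteq A,\qquad \exists r_A.\mn V_0\sqsubseteq\bar A,\qquad A\sqcap\bar A\sqsubseteq\bot. \]
We add the hard axioms $\mn G\sqcap\bar X_i\sqsubseteq\exists\mn{east}.\mn G$ and $\mn G\sqcap\bar Y_i\sqsubseteq\exists\mn{north}.\mn G$. Polynomially many hard inclusions $C\sqsubseteq\bot$ forbid a cell with no tile or two tiles, a disallowed tile in the bottom row, and a successor with an incompatible tile or a wrong coordinate bit. One of them, for example, is $\bar X_1\sqcap X_0\sqcap\exists\mn{east}.\bar X_1\sqsubseteq\bot$.

If $|\mn V^\I|=2$, then every cell has a position and a tile, and all $4^n$ positions occur. If moreover $|\mn G^\I|\leq4^n$, then each position occurs once, so the cells form a tiling. Conversely, every tiling gives such a model. Give $\mn G\sqsubseteq\bot$ weight $1$ and $\mn V\sqsubseteq\bot$ weight $4^n+1$, and let $k=3\cdot4^n+2$. Cost at most $k$ then enforces both cardinality conditions, so BCS holds iff a tiling exists. For a fresh concept name $A'$, the query $A'(o)$ is possible iff BCS holds, and certain iff BCS fails.
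\end{proof}

\begin{remark}\label{rem:corr}
Theorem~1 of \cite{BBJ} places BCS for \dl{ALCO} in \textsc{ExpTime} even when $k$ and the weights are in binary. Its proof uses nominals to simulate a bound $n$ on the size of a concept. This takes $n$ nominals, which is exponential for binary $n$. By Theorem~\ref{thm:grid}, the stated bound would imply $\textsc{ExpTime}=\NExp$. The \textsc{ExpTime} bounds derived from it need the same caution. The data lower bounds of \cite{BBJ}, which we use below, are unaffected.
\end{remark}

With inverse roles and functionality, the leaves of binary trees can act as doubly exponential weights. Appendix~\ref{app:expnp} uses this to prove the following.

\begin{theorem}\label{thm:expnp}
\dec{I}{opt}{p} and \dec{I}{opt}{c} for \ELIF{} are \ExpNP-hard, even with only the weights $1$ and $\infty$.
\end{theorem}

For certain answers to CQs, we work with a more convenient intermediate problem. A TBox is \emph{simple} if its axioms have the forms $A\sqsubseteq\exists r.A'$, $A\sqsubseteq A_1\sqcup\dots\sqcup A_n$ with $n\geq1$, and $\func(r)$. A model of $\langle\T,\A\rangle$ is \emph{closed} if the distinguished concept name $\mn B$ holds only where $\A$ asserts it. The next lemma combines two familiar devices: closed concepts simulate disjunction (cf.\ \cite{NOS}), and dummy matches turn a union of CQs into one CQ (cf.\ \cite{LMN}).

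\begin{lemma}\label{lem:closed}
Let $\T$ be simple, let $\A$ be non-empty, and suppose $\langle\T,\A\rangle$ has a closed model. Let $Q$ be a finite non-empty set of connected BCQs without individuals. In polynomial time, one can compute an \ELIF{} WKB $\K'_\omega$ with weights $1$ and $\infty$, a BCQ $q$, and $k=\optc(\K'_\omega)$ in unary, such that
\[ \K'_\omega\not\models^k_c q\quad\text{iff}\quad\text{some closed model of $\langle\T,\A\rangle$ avoids $Q$.} \]
The new weighted TBox and $q$ depend only on $\T$ and $Q$. The bound $k$ depends only on $\T$ and the number of $\mn B$-assertions. Role inclusions and transitivity axioms may be added to $\T$; they are carried over as hard axioms.
\end{lemma}
\begin{proof}
First replace each $A\sqsubseteq A_1\sqcup\dots\sqcup A_n$ by $A\sqsubseteq\exists r.V$ and all $\exists r.V_i\sqsubseteq A_i$, and assert $V(v_i)$ and $V_i(v_i)$. Here $r$, $V$, $V_i$, $v_i$ are fresh, and $V$ is treated as closed too. This affects neither the existence of a closed model nor that of one avoiding $Q$. Call all symbols used so far, including those of $Q$, \emph{old}. Let $k-1$ be the number of assertions on closed concepts at this point.

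Write $Q=\{q_1,\dots,q_\ell\}$ with disjoint variables, and pick a variable $x_i$ in each $q_i$. Using fresh symbols $\mn U$, $\mn D$, $\mn{sel}_i$ and $a_*$, add:
\begin{itemize}
\item $\mn U(a)$ for each old individual, and $\exists r.\mn U\sqsubseteq\mn U$ for each old role name or inverse $r$;
\item $\mn D(a_*)$, $\mn U\sqcap\mn D\sqsubseteq\bot$, and $A(a_*)$ and $r(a_*,a_*)$ for all old concept and role names;
\item for each $i$, the axiom $\mn U\sqsubseteq\exists\mn{sel}_i^-.C_i$, where $C_i$ is the conjunction of all $\exists\mn{sel}_j.\mn D$ with $j\neq i$.
\end{itemize}
Everything so far is hard. The soft axioms, of weight $1$, are $\mn D\sqsubseteq\bot$ and $\mn U\sqcap C\sqsubseteq\bot$ for each closed concept $C$. Let $q$ be the existential closure of $\bigwedge_i(\mn{sel}_i(u,x_i)\wedge q_i)$.

Every interpretation has cost at least $k$. If the cost is $k$, then $\mn D$ holds only at $a_*$ and the restriction to $\mn U$ is a closed model. Suppose this model has a match of some $q_i$. It extends to a match of $q$: send $u$ to the $\mn{sel}_i$-predecessor of $x_i$ given by the last axiom, and send the variables of all other $q_j$ to $a_*$.

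Conversely, take a closed model and put all its elements in $\mn U$. Add $a_*$ as asserted; it satisfies the old axioms. For each element $y$ of the model and each $i$, add a new element with a $\mn{sel}_i$-edge to $y$ and $\mn{sel}_j$-edges to $a_*$ for $j\neq i$. The result has cost $k$, so $\optc(\K'_\omega)=k$. A match of $q$ in it sends some $x_i$ into the original model, and by connectedness all of $q_i$. So $q$ is avoided if $Q$ was.
\end{proof}

The two remaining reductions encode a deterministic finite automaton $M$ with three two-way read-only heads on the tape ${\triangleright}w\square\square\cdots$. Its total transition function maps a state $s$ and three symbols $\lambda_i$ to a state $s'$ and three moves $\mu_i\in\{-1,0,1\}$. The heads start at position $0$ and never move left of it. The automaton starts in $s_0$ and accepts by reaching $s_{\mathrm{acc}}$, where it stays. Since two heads can serve as counters, such automata simulate Turing machines with elementary overhead \cite{Minsky}.

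We lay out the run along a chain of \emph{numbers} $\mn N$, with predecessor role $\mn p$ and head roles $\mn h_1,\mn h_2,\mn h_3$. Let $\T_0$ consist of
\begin{gather*}
\mn N\sqsubseteq\mn B\sqcup\mn X,\qquad \mn X\sqsubseteq\mn N,\qquad \mn X\sqsubseteq\exists\mn p.\mn N,\qquad \func(\mn p^-),\\
\mn X\sqsubseteq\exists\mn h_i.\mn N,\qquad \mn X\sqsubseteq\textstyle\bigsqcup_s\mn{St}_s.
\end{gather*}
For $n>|w|$ and $\nu\in\{0,n\}$, the ABox $\A_0$ has individuals $b_0,\dots,b_n$. It asserts $\mn N(b_j)$, $\mn p(b_{j+1},b_j)$, and $\mn{Sym}_\lambda(b_j)$ for the symbol $\lambda$ at position $j$. It also asserts $\mn B(b_j)$ for $j\leq\nu$, $\mn X(b_j)$ for $j>\nu$, and the initial configuration $\mn{St}_{s_0}(b_\nu)$, $\mn h_i(b_\nu,b_0)$.

We write queries as positive formulas, in which a term $r(x)$ stands for a new existential variable $y$ with the atom $r(x,y)$. Distributing disjunctions will always give a finite set of connected BCQs. Each reduction supplies a symmetric formula $x\dif y$, meant to detect that two numbers differ. The set $Q_0$ contains $\mn B(x)\wedge\mn X(x)$ and, for each transition as above, the formulas
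\[ \mn X(x)\wedge\mn{St}_s(\mn p(x))\wedge\textstyle\bigwedge_i\mn{Sym}_{\lambda_i}(\mn h_i(\mn p(x)))\wedge\varphi. \]
Here $\varphi$ ranges over the atoms $\mn{St}_{s''}(x)$ with $s''\neq s'$ and, for each $i$, the formula
\[
\begin{array}{ll}
\mn h_i(x)\dif\mn h_i(\mn p(x)) & \text{if }\mu_i=0,\\
\mn h_i(x)\dif\mn p(\mn h_i(\mn p(x))) & \text{if }\mu_i=-1,\\
\mn p(\mn h_i(x))\dif\mn h_i(\mn p(x))\ \vee\ \mn{Sym}_{\triangleright}(\mn h_i(x)) & \text{if }\mu_i=1.
\end{array}
\]
A structure in which $\mn p$, the $\mn h_i$, the states and the symbols describe the true run avoids these formulas, provided that $\dif$ is irreflexive on numbers.

Now take any closed model that avoids $Q_0$. Choose successors for the existential inclusions, follow the ABox edges where these are given, and use function notation for the choices. Then $\mn p$ is an injection from $\mn N\setminus\{b_0\}$ to $\mn N$. Put $e_0=b_0$, and $e_{t+1}=\mn p^{-1}(e_t)$ as long as this exists. These \emph{standard} numbers are pairwise distinct, and $e_j=b_j$ for $j\leq n$. Write $E_t=\{e_0,\dots,e_t\}$. A standard number $e$ is \emph{separated} if $e\dif y$ holds for all $y\in\mn N\setminus\{e\}$, whether standard or not.

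\begin{lemma}\label{lem:run}
Suppose that every standard number is separated and carries its tape symbol. Then for $t>\nu$, $e_t$ satisfies $\mn{St}_s$ iff $s$ is the state of $M$ after $t-\nu$ steps.
\end{lemma}
\begin{proof}
We show by induction from $t=\nu$ that $e_t$ carries the correct state and that $\mn h_i(e_t)=e_j$, where $j$ is the position of head $i$. Let $x=e_{t+1}$. It has some state, and $Q_0$ excludes all wrong ones. If $\mu_i$ is $0$ or $-1$, separation forces $\mn h_i(x)$ to be $e_j$ or $e_{j-1}$ respectively. If $\mu_i=1$, then $\mn h_i(x)\neq b_0$, and separation forces $\mn p(\mn h_i(x))=e_j$. So $\mn h_i(x)=e_{j+1}$.
\end{proof}

The difficulty is to obtain separation, as CQs cannot express inequality. We let each number carry a vector of pointers to earlier numbers. Once the earlier numbers are ordered, these vectors identify the next number, and this in turn allows the order to be extended to it.

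\begin{proposition}\label{prop:ack}
For every $M$ and $d\geq1$, one can compute a simple TBox $\T$ and a set $Q$ with the following property. Given $w$ and $n>|w|$, one can compute in time polynomial in $n$ an ABox $\A$ such that $\langle\T,\A\rangle$ has a closed model, and:
\begin{enumerate}
\item[(1)] if some closed model avoids $Q$, then $M$ accepts $w$;
\item[(2)] if $M$ accepts $w$ within $F_d(n)-n$ steps, then some closed model avoids $Q$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $\nu=n$. Extend $\A_0$ by $\mn{lt}(b_i,b_j)$ for $i<j$, and by $\mn X(a)$ and $\mn{St}_{s_{\mathrm{acc}}}(a)$ for a new individual $a$. Extend $\T_0$ by
\begin{gather*}
\mn X\sqsubseteq\mn{Sym}_\square,\qquad \mn X\sqsubseteq\exists\mn c_1.\mn B,\qquad \mn X\sqsubseteq\exists\mn c_j.\mn N\quad(1<j\leq d),\\
\mn X\sqsubseteq\exists\mn g.\mn P,\qquad \mn P\sqsubseteq\exists\mn g.\mn P,\qquad \mn P\sqsubseteq\exists\mn{lo}.\mn N,\qquad \mn P\sqsubseteq\exists\mn{hi}.\mn N.
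\end{gather*}
An element of $\mn P$ records that its $\mn{lo}$-value is below its $\mn{hi}$-value. Define
\begin{align*}
x\prec y&:=\mn{lt}(x,y)\vee(\mn B(x)\wedge\mn X(y))\vee\exists z\,(\mn{lo}(z,x)\wedge\mn{hi}(z,y)),\\
x\equiv_j y&:=\textstyle\bigwedge_{i\leq j}\exists u\,(\mn c_i(x,u)\wedge\mn c_i(y,u)),\\
x\lhd_j y&:=\textstyle\bigvee_{i\leq j}\bigl(x\equiv_{i-1}y\wedge\mn c_i(y)\prec\mn c_i(x)\bigr),\\
x\unlhd_j y&:=x\lhd_j y\vee x\equiv_j y,\\
x\dif y&:=x\prec y\vee y\prec x\vee x\lhd_d y\vee y\lhd_d x.
\end{align*}
Thus $x\lhd_j y$ says that the first $j$ pointers of $x$ are lexicographically larger than those of $y$. The set $Q$ consists of $Q_0$ and
\begin{align}
&x\unlhd_j\mn c_{j+1}(x)\qquad(1\leq j<d),\tag{Q1}\\
&x\unlhd_d\mn p(x),\tag{Q2}\\
&\mn X(x)\wedge\bigl(\mn{hi}(\mn g(x))\dif x\ \vee\ \mn{lo}(\mn g(x))\dif\mn p(x)\bigr),\tag{Q3}\\
&\mn P(z)\wedge\mn X(\mn{lo}(z))\wedge\bigl(\mn{hi}(\mn g(z))\dif\mn{hi}(z)\ \vee\ \mn{lo}(\mn g(z))\dif\mn p(\mn{lo}(z))\bigr).\tag{Q4}
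\end{align}

(1) Consider a closed model that avoids $Q$. We prove the following by induction on $t\geq n$, as long as $e_t$ exists:
\begin{enumerate}
\item[(a)] $e_i\prec e_j$ whenever $i<j\leq t$;
\item[(b)] $e_i\lhd_d y$ whenever $n<i\leq t$ and $y\in\mn X\setminus E_i$.
\end{enumerate}
Both hold for $t=n$. Note that (b), together with the first two disjuncts of $\prec$, makes every element of $E_t$ separated.

Assume (a) and (b) for $t$, and suppose that $Y_0=\mn X\setminus E_t$ is non-empty. We construct non-empty sets $Y_0\supseteq Y_1\supseteq\dots\supseteq Y_d$. At stage $j$, we show that $\mn c_j$ maps $Y_{j-1}$ into $E_t$, and let $Y_j$ consist of the elements of $Y_{j-1}$ whose $\mn c_j$-value has the largest index. By (a), we then have
\begin{equation}\label{eq:lex}
x\unlhd_j y\quad\text{for all $x\in Y_j$ and $y\in Y_0$, and even $x\lhd_j y$ if $y\notin Y_j$.}
\end{equation}
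Stage $1$ succeeds because $\mn B=E_n$. For $x\in Y_j$ with $j<d$, \eqref{eq:lex} and (Q1) give $\mn c_{j+1}(x)\notin Y_0$, that is, $\mn c_{j+1}(x)\in E_t$. So every stage succeeds.

For $x\in Y_d$, \eqref{eq:lex} and (Q2) likewise give $\mn p(x)\in E_t$. As $x\notin E_t$, this means $x=e_{t+1}$. Hence $Y_d=\{e_{t+1}\}$, and \eqref{eq:lex} yields (b) for $t+1$. All elements of $E_{t+1}$ are now separated. By (Q3) and (Q4), the elements $\mn g(x),\mn g(\mn g(x)),\dots$ therefore have $\mn{hi}$-value $x$ and $\mn{lo}$-values $e_t,e_{t-1},\dots,e_n$. Since also $b\prec x$ for all $b\in\mn B$, we obtain (a) for $t+1$.

If $e_{t+2}$ exists, it lies in $Y_0\setminus Y_d$. So the index vectors of $(\mn c_1(e_t),\dots,\mn c_d(e_t))$, for $t>n$, strictly decrease in the lexicographic order on $\mathbb N^d$. This order is well founded, so $\mn X\subseteq E_t$ for some $t$. In particular, $a$ is standard, and Lemma~\ref{lem:run} shows that $M$ accepts.

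(2) Let $M$ be in state $s_{\mathrm{acc}}$ after $\tau$ steps, where $1\leq\tau\leq F_d(n)-n$. Take the numbers $0,\dots,n+\tau$, with $b_j=j$ and $a=n+\tau$. Give each its tape symbol, and let $n+t$ carry the configuration after $t$ steps.

The pointer vector of $n+1$ is $(n,\dots,n)$. That of $t+1$ is obtained from that of $t$ by decrementing the last non-zero entry and setting all later entries to $t$. If the last $j$ entries at $t+1$ all equal $t$, then they first become all zero at $F_j(t)$. This is immediate for $j=1$. For $j+1$, the first of these entries takes $t+1$ values, each for one countdown of the others, which gives $F_j^{t+1}(t)$. So the vectors are defined up to $F_d(n)\geq n+\tau$.

For $n\leq i<j\leq n+\tau$, add an element $z_{i,j}$ of $\mn P$ with $\mn{lo}$-value $i$ and $\mn{hi}$-value $j$. Put $\mn g(j)=z_{j-1,j}$ and $\mn g(z_{i,j})=z_{\max(i-1,n),j}$. This is a closed model. In it, $\prec$ is the usual order, so $\dif$ is irreflexive and $Q_0$, (Q3) and (Q4) are avoided. The vectors strictly decrease, so (Q2) is avoided. Finally, $\mn c_{j+1}$ is set to $t$ at the first number $t+1$ with given values of $\mn c_1,\dots,\mn c_j$, and does not increase while these values persist. Hence $\mn c_{j+1}(x)$ either has no pointers or has a strictly larger $j$-prefix than $x$. So (Q1) is avoided.

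If we ignore $Q$, the same structure with $\tau=1$ and with $\mn{St}_{s_{\mathrm{acc}}}(a)$ added is a closed model for every $w$.
\end{proof}

\begin{theorem}\label{thm:acklb}
\dec{C}{b}{c} and \dec{C}{opt}{c} for \ELIF{} are \Ack-hard, even with only the weights $1$ and $\infty$ and with $k$ in unary.
\end{theorem}
\begin{proof}
Let $\Lambda$ be a language in \Ack. Its complement is recognized by an automaton $M$ that accepts within $F_n(n)-n$ steps, where $n>|w|$ is a primitive recursive function of $|w|$. Apply Proposition~\ref{prop:ack} with $d=n$, and then Lemma~\ref{lem:closed}. We get $w\in\Lambda$ iff $\K'_\omega\models^k_c q$, where $k=\optc(\K'_\omega)$.
\end{proof}

\subsection{Adding a Transitive Role}

With transitivity, every standard number can be separated even though the chain is infinite.

\begin{theorem}\label{thm:undec}
\dec{C}{b}{c} and \dec{C}{opt}{c} are undecidable for \ELIF{} extended with one role inclusion and one transitivity axiom, both hard. This holds for a fixed weighted TBox, query and cost bound.
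\end{theorem}
\begin{proof}
Fix an $M$ whose language is undecidable, and use $\A_0$ with $n=|w|+1$ and $\nu=0$. Declare the role $\mn t$ transitive, and extend $\T_0$ by
\begin{gather*}
\func(\mn p),\qquad \mn N\sqsubseteq\exists\mn p^-.\mn X,\qquad \mn{Sym}_\square\sqsubseteq\exists\mn p^-.\mn{Sym}_\square,\qquad \mn f\sqsubseteq\mn t,\\
\mn X\sqsubseteq\exists\mn f.\mn Z_0,\qquad \mn Z_0\sqsubseteq\mn Z,\qquad \mn Z_0\sqsubseteq\exists\mn v.\mn B,\\
\mn Z\sqsubseteq\exists\mn v.\mn N,\qquad \mn Z\sqsubseteq\mn{Last}\sqcup\mn{More},\qquad \mn{More}\sqsubseteq\exists\mn f.\mn Z.
\end{gather*}
The intention is that each number starts an $\mn f$-path whose $\mn v$-values list all smaller numbers. Define
\[ x\prec y:=\exists z\,(\mn t(y,z)\wedge\mn v(z,x)),\qquad x\dif y:=x\prec y\vee y\prec x. \]
Let $Q$ consist of $Q_0$, the query $\mn{St}_{s_{\mathrm{acc}}}(x)$, and
\begin{align}
&\mn t(y,z)\wedge\mn{Last}(z)\wedge\mn v(z)\prec\mn p(y),\tag{U1}\\
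&\mn v(z)\prec\mn p(\mn v(\mn f(z))),\tag{U2}\\
&\mn v(\mn f(z))\prec\mn p^-(\mn v(z)).\tag{U3}
\end{align}

To build a closed model, take $\mathbb N$ with the tape symbols and the run of $M$. For $i<y$, add an element $z_{y,i}$ of $\mn Z$ with $\mn v$-value $i$. Link $y,z_{y,0},\dots,z_{y,y-1}$ into an $\mn f$-path, and let $\mn t$ be the transitive closure of $\mn f$. Put $z_{y,0}$ in $\mn Z_0$, $z_{y,y-1}$ in $\mn{Last}$, and all $z_{y,i}$ with $i<y-1$ in $\mn{More}$. On numbers, $\prec$ is the usual order. A match of (U1), (U2) or (U3) would require $i\prec i$ for some $i$. So this model avoids $Q$ if $M$ does not accept $w$.

Conversely, consider a closed model that avoids $Q$. All $e_t$ exist and carry their tape symbols. We prove by induction on $j$:
\[ \text{for every $y\in\mn N\setminus E_j$, there is $z\in\mn Z$ with $\mn t(y,z)$ and $\mn v(z,e_j)$.} \]
For $j=0$, use the $\mn f$-successor of $y$ in $\mn Z_0$. For the step, let $y\in\mn N\setminus E_{j+1}$, and take $z$ from the claim for $j$. As $\mn p(y)\notin E_j$, we have $e_j\prec\mn p(y)$. By (U1), $z$ is not in $\mn{Last}$. So it has an $\mn f$-successor $z'\in\mn Z$, which satisfies $\mn t(y,z')$ and has a $\mn v$-successor $y'\in\mn N$.

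If $y'\notin E_{j+1}$, then $e_j\prec\mn p(y')$ by the induction hypothesis, which matches (U2). If $y'\in E_j$, then $y'\prec e_{j+1}$ by the induction hypothesis, which matches (U3). Hence $y'=e_{j+1}$, as required.

It follows that every standard number is separated. By Lemma~\ref{lem:run}, $M$ does not accept $w$. We conclude with Lemma~\ref{lem:closed}. There is only one $\mn B$-assertion, so $k$ does not depend on $w$.
\end{proof}

\section{Data Complexity}

We now fix the weighted TBox, the query and $k$, so that $\kappa$, $m$, $L$ and $Z$ are constants.

\subsection{Upper Bounds}

\begin{theorem}\label{thm:data}
The following hold in data complexity for \dl{ALCHOIQ}.
\begin{enumerate}
\item[(1)] BCS and \dec{C}{b}{p} are in NP, and \dec{C}{b}{c} is in coNP.
\item[(2)] \dec{C}{opt}{p} and \dec{I}{opt}{c} are in $\Delta^p_2$, and in $\Theta^p_2$ for unary or bounded assertion weights.
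\item[(3)] \dec{C}{opt}{c} is primitive recursive for each TBox and query.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) The procedures of Theorem~\ref{thm:nexp} for BCS, \dec{C}{b}{p} and the complement of \dec{I}{b}{c} run in nondeterministic polynomial time, even if $k$ is part of the input. For \dec{C}{b}{c}, the bound \eqref{eq:size} is a constant. So the blueprint has polynomial size, and Lemma~\ref{lem:check} verifies it in polynomial time.

(2) By \eqref{eq:optc}, a finite optimal cost has polynomially many bits. Its value is polynomial for unary or bounded weights. We find it by binary search and make one more oracle call.

(3) The function $F_{2L+2}$ in \eqref{eq:size} is now fixed, so the procedure of Theorem~\ref{thm:ackub} is primitive recursive.
\end{proof}

Item (3) improves sharply if inverse roles and counting do not occur together. The $\Delta^p_2$ bound for \dl{ALCHIO} in the next theorem is due to \cite{BM}; our argument covers it as well.

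\begin{theorem}
For \dl{ALCHOQ} and \dl{ALCHIO}, \dec{C}{opt}{c} is in $\Delta^p_2$ in data complexity, and in $\Theta^p_2$ for unary or bounded assertion weights.
\end{theorem}
\begin{proof}
Let $\I$ have finite optimal cost and avoid $q$. Comparing it with the interpretation of Proposition~\ref{prop:count}(2) shows that it has polynomially many TBox violations, because the TBox weights are fixed. So $S_0$ has polynomial size.

Take $S=S_0$. Call two elements outside $S$ equivalent if they have the same shape and the same elements of $S$ at the same addresses. There are at most $Z(|S|+1)^L$ classes. Letting $d^*$ be a fixed member of the class of $d$ gives (G1).

The proof of Proposition~\ref{prop:forest} uses (G2) only to show that edges made by (c) are not counted at the root. In \dl{ALCHIO} this is automatic: all restrictions have $n=1$, so no edge of $\I$ is counted at either end. In \dl{ALCHOQ}, only outgoing edges matter. We restrict labels to role names, let each instruction create only edges that leave the node executing it, and always take $j'=0$ in (d). Every edge leaving a node then fills one of its slots or joins two roots as in $\I$. So (ii) and (iii) hold without (G2), and the arguments for cost and query are unchanged.

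In both cases the blueprint has polynomial size. After computing $\optc(\K_\omega)$ as in Theorem~\ref{thm:data}(2), one oracle call tests whether it exists.
\end{proof}

\subsection{Lower Bounds}

The NP, coNP, $\Theta^p_2$ and $\Delta^p_2$ lower bounds of Table~\ref{tab} hold already for \EL{} and IQs \cite[Section~5.2]{BBJ}. It remains to show that Theorem~\ref{thm:data}(3) is optimal.

\begin{theorem}\label{thm:pr}
For every primitive recursive language $\Lambda$, there are a weighted \ELIF{} TBox and a BCQ for which $\Lambda$ reduces in polynomial time to \dec{C}{opt}{c}. Only the weights $1$ and $\infty$ are needed.
\end{theorem}
\begin{proof}
There are constants $d$ and $c\geq1$ and an automaton $M$ that recognizes the complement of $\Lambda$ within $F_d(n)-n$ steps, where $n=|w|+c$. Apply Proposition~\ref{prop:ack} and Lemma~\ref{lem:closed}. The resulting weighted TBox and query depend only on $M$ and $d$.
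\end{proof}

By the time hierarchy theorem, no single primitive recursive time bound thus covers all TBoxes and queries.

\subsection{Taking $k$ Into Account}

The proof of Theorem~\ref{thm:data} shows that the bounds for BCS, \dec{C}{b}{p} and \dec{I}{b}{c} survive when $k$ is given in binary as part of the input. The coNP bound for \dec{C}{b}{c} does not. The problem stays primitive recursive by \eqref{eq:size}, but the reduction of Theorem~\ref{thm:pr} applies to it, even with unary $k$.

\subsection{Consequences for Classical Entailment}

\begin{corollary}
For all DLs between \dl{ALCOIF} and \dl{ALCHOIQ}, BCQ entailment is \Ack-complete in combined complexity and coNP-complete in data complexity. For \dl{SHOIF}, with transitive roles allowed in the query, it is undecidable, even for a fixed TBox and query.
\end{corollary}
\begin{proof}
For the upper bounds, make all statements hard and apply Theorems~\ref{thm:ackub} and~\ref{thm:data}(1) with $k=0$. Hardness for coNP is known already for \dl{ALC} \cite{Schaerf}.

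For the other lower bounds, modify the KB of Lemma~\ref{lem:closed}. Replace $\mn D\sqsubseteq\bot$ by $\mn D\sqsubseteq\{a_*\}$, and replace each soft $\mn U\sqcap C\sqsubseteq\bot$ by $\mn U\sqcap C\sqsubseteq\{a_1\}\sqcup\dots\sqcup\{a_j\}$, where $a_1,\dots,a_j$ are the old individuals asserted to be in $C$. The models of the resulting KB are exactly the interpretations of cost $k$. So the reductions of Theorems~\ref{thm:acklb} and~\ref{thm:undec} carry over, and in the latter the TBox remains fixed.
\end{proof}

\section{Related Work}

The closest works on cost-based semantics are \cite{BBJ} and \cite{BM}. Their upper bounds for data complexity guess a finite interpretation. We instead guess star multiplicities or a blueprint, both of which may describe infinite interpretations. Stars, colourings and integer programs come from Pratt-Hartmann's analysis of two-variable logic with counting \cite{PH}. Similar programs give the data complexity of satisfiability and instance queries for \dl{ALCHOIQ} with closed predicates \cite{LOS}. Proposition~\ref{prop:count} adds the accounting of costs to this method.

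The idea that all but finitely many nominal-like elements can be replaced by look-alikes is due to Rudolph and Glimm \cite{RG}. They combine it with two semi-decision procedures, which yields no bound. Lemma~\ref{lem:generic} obtains the finite set by a refinement process, whose length is estimated as for controlled decreasing sequences (cf.\ \cite{Schmitz}).

Glimm, Kazakov and Lutz \cite{GKL} already use a query, together with predecessors and functionality, to create many nominal-like elements. Proposition~\ref{prop:ack} goes further by letting those elements serve as the digits of later ones. Rudolph \cite{Rudolph} proved that \emph{finite} entailment of unions of CQs is undecidable for \dl{SHOIF}. Theorem~\ref{thm:undec} concerns unrestricted models, where nonstandard numbers cannot be excluded and must instead be kept apart from the standard ones.

\section{Conclusion}

We have classified all the decision problems of cost-based semantics, in combined and data complexity, for the DLs between \ELIF{} and \dl{ALCHOIQ}. Certain answers to CQs are decidable throughout this range but \Ack-complete, and adding transitivity makes them undecidable.

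Some questions remain for weaker logics. For DLs that do not contain \ELIF, such as \dl{ALCHIO}, \dl{ALCHOQ} and the DL-Lite dialects, we have not determined the exact combined complexity of \dec{C}{b}{c} or of the opt-cost problems. We have also charged a functionality axiom once per offending element. Charging it once per pair of successors, an alternative raised in \cite{BBJ}, leaves our lower bounds intact, since they use only hard functionality axioms. The upper bounds would have to be revisited.

\appendix
\section{Proofs for Section 4}

\subsection{Proof of Proposition~\ref{prop:count}}\label{app:count}

We use two facts about a system of $R$ linear equations whose coefficients and constants are integers of absolute value at most $a$. If it has a solution over $\mathbb N$, then it has one with at most $2R\log_2(4Ra)$ non-zero entries \cite{ES}. If it has $v$ variables and a solution over $\mathbb N$, then it has one with all entries at most $v(Ra)^{2R+1}$ \cite{Pap}.

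\paragraph{Certificates.}
A certificate has a non-empty set of \emph{colours}. Each colour has a type, is \emph{named} or \emph{anonymous}, and is \emph{single} or \emph{large}. A \emph{coloured slot} $(\rho,c')$ consists of a label and a target colour, and is marked \emph{mutual} or \emph{one-way}. The certificate further contains:
\begin{itemize}
\item an interpretation of the concept and role names on $\Ind$;
\item for each individual, a named colour and at most $m$ coloured slots with anonymous targets;
\item a multiplicity $x_\sigma\in\mathbb N\cup\{\infty\}$ for each \emph{profile} $\sigma$, that is, each anonymous colour with a list of at most $m$ coloured slots.
\end{itemize}
Its \emph{elements} are the individuals and $x_\sigma$ copies of each profile $\sigma$. We require the following.
\begin{enumerate}
\item[(C1)] The type and slots of each element form a star. For an individual, we include here one extra slot per other individual, as given by the interpretation on $\Ind$. The types of individuals agree with that interpretation, and $\{a\}$ is in the type of $a$ and of no other element.
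\item[(C2)] If an element of colour $c$ has a one-way slot $(\rho,c')$, then the slot formed by $\rho^-$ and the type of $c$ is not counted by the type of $c'$. An element has at most one mutual slot toward each colour, and none toward its own. It has at most one coloured slot toward each single colour, and none toward its own colour if that is single.
\item[(C3)] Single colours have one element, and large colours have at least $3m$.
\item[(C4)] For all $c$, $c'$, $\rho$, there are as many elements of colour $c$ with a mutual slot $(\rho,c')$ as elements of colour $c'$ with a mutual slot $(\rho^-,c)$.
\item[(C5)] If $c$ is single and $c'\neq c$, then the element of colour $c$ has no more one-way slots toward $c'$ than there are elements of colour $c'$ with no coloured slot toward $c$.
\end{enumerate}

The \emph{value} of the certificate is a sum of weights. It charges the violations on $\Ind$, including those of assertions, and the violations that each anonymous element has by its type and loop label. It also charges violations of role inclusions on coloured slots. A mutual slot is charged for the outgoing ordered pair, and a one-way slot for both ordered pairs. The value has the form $\gamma_0+\sum_\sigma\gamma_\sigma x_\sigma$, with $0\cdot\infty=0$.

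\paragraph{From interpretations to certificates.}
Let $\I$ have finite cost. The graph of mutual pairs has degree at most $m$. So $m^2+1$ colours suffice to distinguish all elements at distance one or two in it. Refine this colouring by type and by membership in $\Ind$. Then split each class with fewer than $3m$ elements into singletons. This leaves $2^{O(\kappa)}$ colours.

Let the coloured slots of an anonymous element describe all its witnesses, and those of an individual its anonymous witnesses. Record all infinite multiplicities as $\infty$. Conditions (C1)--(C4) follow from the construction and \eqref{eq:unc}. Condition (C5) holds because the targets of an element's one-way slots are distinct and do not have that element as a witness. Each charge corresponds to a different violation in $\I$, so the value is at most $\cost(\I)$.

\paragraph{From certificates to interpretations.}
Give the elements the concept names and loops of their types, and interpret roles on $\Ind$ as specified. Consider each pair of colours $c,c'$, possibly equal and not both named. Fill the mutual slots using bijections given by (C4). By (C2), this creates no loop and uses no pair twice.

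Suppose that one of the colours, say $c$, is single. Fill each one-way slot toward $c$ by its unique element. Fill that element's one-way slots toward $c'$ by distinct elements that have no coloured slot toward $c$. These exist by (C5).

Suppose instead that both colours are large. Following \cite{GKV}, split every large colour into parts $0,1,2$ of at least $m$ elements each. An element in part $i$ fills its one-way slots by distinct elements in part $i+1\bmod3$ of the target colour, avoiding its mutual partner. There is enough room, as it has at most $m$ coloured slots.

In both cases, no pair is used twice. By (C1) and (C2), Lemma~\ref{lem:truth} applies. So all elements have the intended types, and the cost equals the value of the certificate.

\paragraph{Small certificates.}
Take a certificate of finite value obtained from $\I$, and fix everything except the multiplicities. Then (C3)--(C5) are $R=2^{O(\kappa)}$ linear constraints. Their coefficients are at most $m$, and their constants are at most $m(|\Ind|+3)$.

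For each infinite side of a constraint, keep one profile of infinite multiplicity that contributes to it. Set all other infinite multiplicities to $0$. All constraints remain true, and the kept profiles have $\gamma_\sigma=0$. Constraints with an infinite side now hold whatever the finite multiplicities are. The remaining constraints, with slack variables, form a system over $\mathbb N$ whose other variables are the profiles of finite positive multiplicity.

For (1), add the constraint that the value is at most $k$, and apply the two facts in turn. The number of profiles used and the bit length of their multiplicities become polynomial in $|\K_\omega|+|k|+2^\kappa$. Such a certificate can be guessed and checked within the claimed time. To forbid $r$-loops, allow only types whose loop label omits $r$.

For (2), apply the two facts without that constraint. The finite multiplicities then sum to at most $(|\Ind|+2)^{2^{O(\kappa)}}$. Only profiles occurring in $\I$ are used, so the cost stays finite, and the interpretation on $\Ind$ is unchanged. Each element is charged at most $(2m+1)|\T|$ TBox violations, apart from at most $|\T||\Ind|^2$ on pairs of individuals. This gives the stated bound.\qed

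\subsection{Proof of Theorem~\ref{thm:expnp}}\label{app:expnp}

We use Krentel's encoding of oracle answers as the bits of an optimum \cite{Krentel}. Let a clocked exponential-time machine with an NP oracle decide $\Lambda$. We may assume that on input $w$ it asks exactly $t$ questions, whatever the answers.

Consider the following nondeterministic procedure on $w$ and a bit string $\beta_0\beta_1\cdots$. It simulates the machine, taking the $i$-th answer to be yes iff $\beta_{t+1-i}=0$. It verifies each yes by guessing a certificate. Finally, it checks that $\beta_0=1$ iff the simulation accepts. Some string is accepted, namely one with all answers no. An accepted string that minimizes $\sum_x\beta_x2^x$ records the true answers, by induction on $i$. For this string, $\beta_0=1$ iff $w\in\Lambda$.

The tableau encoding turns the procedure into a tiling instance, with $n$ polynomial in $|w|$, in which each tile carries a bit. The bit strings on the bottom rows of its tilings are exactly the accepted strings of length $2^n$. Take the hard statements of Theorem~\ref{thm:grid} for this instance. Add the hard axiom $T_\theta\sqsubseteq\mn{Bit}$ for tiles with bit $1$, and $T_\theta\sqcap\mn{Bit}\sqsubseteq\bot$ for the others. We impose three penalties:
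\begin{itemize}
\item $2^{2^n+2n+1}$ for each element of $\mn V$;
\item $2^{2^n}$ for each element of $\mn G$;
\item $2^x$ for each cell at a position $(x,0)$ that satisfies $\mn{Bit}$.
\end{itemize}

A penalty $2^j$ is implemented by a binary tree of height $j$. We use a role $\mn{ch}$ with $\func(\mn{ch}^-)$, and a concept $\mn{Tr}$ disjoint from $\mn V$ and $\mn G$. Heights are written in binary, using $O(n)$ pairs of disjoint concept names. For each of its penalties, an element has a $\mn{ch}$-successor in $\mn{Tr}$ of the corresponding height. For the third penalty, this successor copies the bits of $x$ along $\mn{ch}^-$. A node of positive height has two $\mn{ch}$-successors in $\mn{Tr}$, lying in disjoint concepts, whose height is one less. Copying and decrementing take polynomially many inclusions that determine a bit of a node from the bits of its parent.

All these axioms are hard and belong to \ELIF. The only soft axiom forbids nodes of height $0$ and has weight $1$. The different penalties of one element have different heights. Since $\mn{ch}^-$ is functional and penalized elements are outside $\mn{Tr}$, all the trees are disjoint. So the cost is at least the total penalty, with equality when there are no superfluous nodes.

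Every tiling gives a model of cost
\[ 2\cdot2^{2^n+2n+1}+4^n\cdot2^{2^n}+\textstyle\sum_x\beta_x2^x, \]
where the last sum is below $2^{2^n}$. A third element of $\mn V$ would cost more than this. So would more than $4^n$ cells. Hence every optimal interpretation describes a tiling with minimal $\sum_x\beta_x2^x$. The query $\mn{Bit}(o)$ therefore holds in all optimal interpretations if $w\in\Lambda$, and in none otherwise.\qed

\end{document}
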